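\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{bm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{conj}{Conjecture}
\newtheorem{rem}{Remark}[section]
\newtheorem{prob}{Problem}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bi}{{\bm i}}
\newcommand{\bl}{{\bm l}}
\newcommand{\bn}{{\bm n}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\wid}{wd}

\begin{document}

\title[Uniqueness of solutions to $a^x+b^y=c^z$]
{Uniqueness of solutions to purely exponential equations with three terms, and gaps between perfect powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A conjecture of Scott and Styer says that, outside an explicit list of triples of relatively prime integers $a,b,c>1$, the equation $a^x+b^y=c^z$ never has two solutions $(x,y,z)$ and $(X,Y,Z)$ in positive integers.
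We prove that for any fixed $N$ only finitely many triples, all effectively computable, have two solutions with $c^z \le \min\{a^x,b^y,a^X,b^Y\}^N$.
No base and no exponent is fixed.
This contains the theorem of Le and Miyazaki on fixed $c$.
Up to finitely many exceptions, it also proves Terai's conjecture in every one-parameter polynomial family, and Bennett's conjecture on $a^x-b^y=c$ for coprime $a,b$ and $c \le b^N$.
The main tool is a new lower bound for the difference of two perfect powers.
It proves Pillai's conjecture in the range $a^x \le \exp((xy)^{2-\varepsilon})$, whereas linear forms in logarithms reach only $a^x \le \exp(\kappa xy)$ with a small constant $\kappa$.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec-intro}
%%%%%%%%%%%%%%%%%%%%%%%%%%%

One of the few unit equations for which a best possible bound for the number of solutions is known is
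\begin{equation}\label{abc}
a^x+b^y=c^z.
\end{equation}
Here $a,b,c>1$ are relatively prime integers, and the unknowns $x,y,z$ are positive integers.
We refer to \cite{LeScSt} for the history of this equation, and to \cite{Wa} for its connection with Pillai's conjecture.
The bound is due to Miyazaki and Pink \cite{MiyPi}.

\begin{prop}
Unless $\{a,b\}=\{3,5\}$ and $c=2,$ equation \eqref{abc} has at most two solutions.
\end{prop}

The central question is now to decide when a second solution exists.
Scott and Styer \cite{ScSt} proposed the following answer.

\begin{conj}\label{atmost1}
Suppose that $a<b,$ that none of $a,b,c$ is a perfect power, and that \eqref{abc} has more than one solution.
Then $(a,b,c)=(2,2^r-1,2^r+1)$ for some $r,$ or $(a,b,c)$ is one of
\begin{gather*}
(3,5,2),\ (3,13,2),\ (2,5,3),\ (2,7,3),\ (2,3,11),\ (3,10,13),\ (2,3,35),\\
(2,89,91),\ (2,5,133),\ (2,3,259),\ (3,13,2200),\ (2,91,8283).
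\end{gather*}
\end{conj}

This contains the conjecture of Terai \cite{Te}, which predicts that a solution with $x,y,z>1$ is in general the only one.
It also contains the coprime case of the conjecture of Bennett \cite[Conjecture 1.2]{Ben} on $a^x-b^y=c$ with $c>1$.

Earlier work goes mainly in two directions.
In the first, one prescribes a solution, lets the bases run through a special family, and shows that there is no other solution.
Many families have been treated one by one (see \cite{LeScSt}, and \cite{Lu} for a family with two parameters).
In the second direction one fixes $c$ (see \cite{MiyPi2,MiyPi3,MiyScSt}).
There the most general result is that of Le and Miyazaki \cite{LeMiy}.

\begin{prop}\label{prop-LM}
For each $c,$ only finitely many pairs $(a,b)$ give more than one solution to \eqref{abc}$.$
\end{prop}

Our purpose is a finiteness theorem in which all three bases and all exponents vary.
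Two solutions to \eqref{abc} form the system
\begin{equation}\label{sys}
\begin{cases}
\,a^x+b^y=c^z,\\
\,a^X+b^Y=c^Z,
\end{cases}
\qquad (x,y,z)\ne(X,Y,Z),\quad z \le Z.
\end{equation}

\begin{thm}\label{th-main}
For any $N \ge 1$ there is an effectively computable number $K(N)$ with the following property.
If $a,b,c>1$ are relatively prime, and \eqref{sys} holds with
\begin{equation}\label{hyp}
c^z \le \min\{a^x,\,b^y,\,a^X,\,b^Y\}^N,
\end{equation}
then $c^z \le K(N).$
In particular, $\max\{a,b,c\} \le K(N).$
\end{thm}

Thus, in any infinite sequence of triples with two solutions, one of the four summands has size $(c^z)^{o(1)}$.
The infinite family in Conjecture \ref{atmost1} has a summand equal to $2$, so \eqref{hyp} cannot simply be omitted.
For fixed $c$, condition \eqref{hyp} holds automatically with a suitable $N$.
Hence Theorem \ref{th-main} contains Proposition \ref{prop-LM} in an effective form (Remark \ref{rem-LM}).
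For the conjectures of Terai and Bennett it gives the following.

\begin{cor}\label{cor-terai}
Fix $N \ge 1.$
Outside a finite and effectively computable set of triples $(a,b,c),$ a solution to \eqref{abc} with $c^z \le \min\{a,b\}^N$ is the only solution.
\end{cor}

For example, let $A^p+B^q=C^r$ be any identity between nonconstant polynomials in $\Z[t]$ with positive leading coefficients, where $p,q,r \ge 1$.
Then $(p,q,r)$ is the only solution to $A(n)^x+B(n)^y=C(n)^z$ for every large $n$ with $\gcd(A(n),B(n))=1$.

\begin{cor}\label{cor-bennett}
Fix $N \ge 1.$
Outside a finite and effectively computable set of triples of positive integers $(a,b,c)$ with $a,b>1$ and $\gcd(a,b)=1,$ the equation $a^x-b^y=c$ has at most one solution in positive integers with $b^y \ge c^{1/N}.$
\end{cor}

Bennett \cite[Theorem 1.4]{Ben} proved this, with no exceptions, in the range $b^y \ge 6000c$.

The difficult case of Theorem \ref{th-main} is that in which $Z/z$ is large and $b^Y$ is tiny compared with $c^Z$.
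Then $a^X$ and $c^Z$ are very close perfect powers with unbounded bases and exponents, which is the situation of Pillai's conjecture.
To describe what is needed, for integers $a,b,x,y>1$ with $a^x \ne b^y$ put
\[
H=\log\max\{a^x,b^y\}, \qquad h=\frac{H}{xy}.
\]
When the two powers are close, $\log a\,\log b$ is about $hH$.
For this reason, bounds for linear forms in two logarithms such as \cite{La} say nothing about $|a^x-b^y|$ once $h$ exceeds a small absolute constant.
Our second theorem goes beyond this limit.

\begin{thm}\label{th-gap}
For any $\varepsilon$ with $0<\varepsilon\le1$ there is an effectively computable $\kappa=\kappa(\varepsilon)>0$ such that
\[
\log\bigl(2\,|a^x-b^y|\bigr) \ge \frac{\kappa H}{(1+h)^{2+\varepsilon}}
\]
for all integers $a,b>1$ and $x,y \ge 1/\kappa$ with $a^x \ne b^y.$
\end{thm}

\begin{cor}\label{cor-pillai}
For any positive integer $d$ and any $\varepsilon>0,$ the equation $a^x-b^y=d$ has only finitely many solutions in integers $a,b,x,y>1$ with
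\[
a^x \le \exp\bigl((xy)^{2-\varepsilon}\bigr),
\]
and they are effectively computable.
\end{cor}

We do not prove Conjecture \ref{atmost1}, even up to finitely many exceptions, nor Pillai's conjecture without the restriction on $a^x$.

The proof of Theorem \ref{th-main} has three parts.
When $Z/z$ is large, we use the congruences modulo powers of $b$ given by the two equations to bound the number $h$ attached to $a^X$ and $c^Z$ from above.
This bound is logarithmic, so it just misses the range of Baker's method.
The second part is Theorem \ref{th-gap}, which covers the missing range.
Finally, when $Z/z$ is bounded, the solutions lie on finitely many curves, which we treat by an argument of Runge's type.

Both theorems use interpolation determinants in the sense of Laurent.
For Theorem \ref{th-gap} the closest earlier work is that of Zhang and Pasten on the $abc$-conjecture (see \cite{Pa}).
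We borrow from it a determinant in many variables with two families of rows and a thin set of exponents; a gain from the box principle also appears there.
In our situation the bases are large, and the Archimedean loss in the determinant outweighs that gain.
The new point is that the main term of this loss is cancelled exactly by divisibility at half of the primes in a long interval.
The divisibility resembles the common factors of Pad\'e approximants used by Chudnovsky \cite{Ch}.
Our Archimedean construction imitates the classical Baker--Akhiezer function, and our use of semistability follows Faltings and W\"ustholz \cite{FaWu}.

The paper is arranged as follows.
Section \ref{sec-2} collects known results.
Sections \ref{sec-3} and \ref{sec-4} deduce Theorem \ref{th-main} from Theorem \ref{th-gap}, which is proved in Section \ref{sec-5}.
The corollaries are proved in Section \ref{sec-6}, and the last section poses a problem on the remaining case.

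%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Known results}\label{sec-2}
%%%%%%%%%%%%%%%%%%%%%%%%%%%

All constants implied by $\ll$, $\asymp$ and $O$ are effectively computable.
We write $\{\cdot\}$ for the fractional part and $\|\cdot\|$ for the distance to the nearest integer.

Zariski \cite[Sec.\,6]{Za} proved that if a line bundle on a smooth projective surface has only finitely many base points, then some positive power of it has none.
We use this as follows.

\begin{lem}\label{lem-zariski}
Let $\phi_1,\phi_2$ be nonzero coprime elements of $\Q[\xi^{\pm1},\zeta^{\pm1}],$ and let $\psi \in (\Q^*)^2.$
Then there are $n \ge 1$ and $R \in \Q[\xi^{\pm1},\zeta^{\pm1}]$ with $R(\psi) \ne 0$ such that
\[
w(R) \ge n\min\{w(\phi_1),w(\phi_2)\}
\]
for every real valuation $w$ of $\Q(\xi,\zeta),$ trivial on $\Q,$ whose center on $\PP^1\times\PP^1$ is not $\psi.$
\end{lem}

\begin{proof}
Blow up $\PP^1\times\PP^1$ to resolve all points of indeterminacy of $\phi_1/\phi_2$ other than $\psi$.
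On the new surface let $E=-\min\{\dv\phi_1,\dv\phi_2\}$.
Then $E$ is zero near $\psi$, and $\phi_1,\phi_2$ generate $\mathcal O(E)$ outside $\psi$.
By Zariski's theorem, some $\mathcal O(nE)$ has a section $R$ with $R(\psi)\ne0$.
It has no pole on the torus, and at any point other than $\psi$ one of $R/\phi_1^n$, $R/\phi_2^n$ is regular.
\end{proof}

Next is a local form of Weil's decomposition theorem (cf.~\cite{Bo}).
Let $\mathcal Z$ be a smooth projective curve over $\Q$.
For a closed point $P$, let $f_P$ be a nonconstant function with no pole other than $P$.

\begin{lem}\label{lem-weil}
Fix $g \in \Q(\mathcal Z)^*$ and $P.$
The following hold, effectively and uniformly in the prime $p$ and in the point $\psi\in\mathcal Z(\Q)$ outside a finite set.
\begin{itemize}
\item[\rm(i)] If $|f_P(\psi)|_p$ is large, then
$\log|g(\psi)|_p=\frac{\ord_P g}{\ord_P f_P}\log|f_P(\psi)|_p+O(1).$
\item[\rm(ii)] If $|g(\psi)|_p$ is large, then so is $|f_{P'}(\psi)|_p$ for some pole $P'$ of $g.$
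\end{itemize}
\end{lem}

Indeed, $g^{\ord_Pf_P}f_P^{-\ord_Pg}$ and its inverse are integral over the local ring of $\Q[1/f_P]$ at $0$, which gives (i).
Also $g$ is integral over $\Q[\sum_{P'}f_{P'}]$, which gives (ii).

The remaining three results are needed for Theorem \ref{th-gap}.

\begin{prop}[{\cite[Corollary 6.4.14]{Laz}}]\label{prop-sym}
Every symmetric power of a semistable vector bundle on a smooth complex projective curve is semistable.
\end{prop}

\begin{prop}[H\"ormander \cite{Ho}, Demailly \cite{De}]\label{prop-L2}
Let $\Omega\subset\CC^2$ be a pseudoconvex domain.
Let $\Phi=\Phi_0+\Phi_1,$ where $\Phi_0$ is smooth and strictly plurisubharmonic on $\Omega,$ and $\Phi_1$ is plurisubharmonic.
Let $\alpha$ be a smooth $\bar\partial$-closed $(0,1)$-form, and let $|\alpha|$ be its norm with respect to the Levi form of $\Phi_0.$
If $\int_\Omega|\alpha|^2e^{-\Phi}$ is finite, then $\bar\partial g=\alpha$ has a solution with
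$\int_\Omega|g|^2e^{-\Phi}\ll\int_\Omega|\alpha|^2e^{-\Phi},$
the implied constant being absolute.
\end{prop}

\begin{lem}\label{lem-primes}
For $0<\eta<1$ there is an effectively computable $C_0 \ge 1$ with the following property.
Let $P \ge C_0,$ and let $\mu,\nu$ be real numbers with $\|i\mu+j\nu\| \ge C_0/P$ for all integers $i,j$ with $0<\max\{|i|,|j|\}\le C_0.$
Then
\[
\Bigl|\sum_{p \le P,\ \{p\mu\}-\{p\nu\}\ge\eta}\log p\ -\frac P2\,\Bigr| \le 2\eta P.
\]
\end{lem}

\begin{proof}
The condition on $p$ defines a triangle of area $(1-\eta)^2/2$.
Bound its characteristic function from above and below by trigonometric polynomials.
It then suffices to show that $\sum_{p\le P}e^{2\pi ip\beta}\log p$ is at most a prescribed small multiple of $P$, provided $P \ge C$ and $\|k\beta\|\ge C/P$ for $1\le k\le C$, with $C$ large.
This is classical \cite[Chs.\,20, 25, 26]{Da}.
Vinogradov's estimate applies unless $\beta=r/k+\theta$ with $\gcd(r,k)=1$ and $k,P|\theta|\le(\log P)^{10}$.
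In that case Page's theorem gives the bound $O(P\sqrt k/\varphi(k))+o(P)$, including the term of a possible exceptional zero.
This suffices for large $k$.
For bounded $k$, the prime number theorem in progressions gives $O(1/|\theta|)+o(P)$.
All these estimates are effective.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{th-main} for main case}\label{sec-3}
%%%%%%%%%%%%%%%%%%%%%%%%%%%

Assume \eqref{sys} and \eqref{hyp}.
Then $a,b,c$ are pairwise coprime, and by symmetry we may assume $b^Y<a^X$.
In this section and the next, constants depend only on $N$.
Put
\begin{gather*}
H_1=\log c^z,\quad H_2=\log c^Z,\quad B_1=\log b^y,\quad B_2=\log b^Y,\\
q=\frac{B_2}{H_2},\quad \mu=\frac zZ,\quad \nu=\frac xX,\quad \omega=\mu-\nu,\quad \Lambda=|\omega|H_2,\\
\psi=(\xi_0,\zeta_0)=(a^x/c^z,\ a^X/c^Z).
\end{gather*}
We have to show $H_1\ll1$, so we suppose that $H_1$ is large.
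Then
\begin{equation}\label{basic}
H_1/N\le B_1<H_1,\quad H_1/N\le B_2,\quad \mu/N\le q<1,\quad \nu\le2\mu.
\end{equation}
Since $\omega H_2=H_1-\log a^x+\nu\log\zeta_0$ and $1/2<\zeta_0<1$, we have $\Lambda\le H_1-\log a^x+2$.
If $a^x>b^y$, this is at most $3$.
Otherwise it is at most $(1-1/N)H_1+2$, while $B_1\ge H_1-1$.
In both cases $\Lambda\le(1-\frac1{2N})B_1$.
Hence the number
\[
r=\min\bigl\{(B_1/\Lambda)^{1/4},\,N+2\bigr\}
\]
(with $r=N+2$ if $\Lambda=0$) satisfies $r\ge1+\frac1{8N}$.

For a nonzero $R=\sum_if_i(\zeta)\xi^i$ in $\Q[\xi^{\pm1},\zeta^{\pm1}]$, define
\begin{align*}
v_1(R)&=\min_i\,(\ord_0f_i+\nu i),\\
v_2(R)&=\min_i\,(-\deg f_i-\mu i),\\
v_3(R)&=\min_i\,\bigl((1-q)\ord_1f_i+\omega i\bigr).
\end{align*}
Let $v(R)$ be the least value of $nB_1+lB_2$ over the monomials $(\xi-1)^n(\zeta-1)^l$ in the Taylor expansion of $R$ at $(1,1)$.
These four functions are valuations.
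Let $\wid R$ be the difference between the largest and the smallest $i$ with $f_i\ne0$.
Fix a sufficiently small $\sigma=\sigma(N)>0$, and put
\[
\delta(R)=-H_2\,\bigl(v_1(R)+v_2(R)+v_3(R)\bigr),\qquad
\delta^*(R)=\delta(R)+\sigma qH_1\wid R.
\]
The functions $v,\delta,\delta^*$ are nonnegative, additive on products, and zero on monomials.

The number $\delta$ measures size at $\psi$.
Namely, suppose that $\xi^i\zeta^j(1-\zeta)^k$, with $k\ge0$, has $v_s\ge w_s$ for $s=1,2,3$, where $Xw_1,Zw_2\in\Z$.
Then
\begin{equation}\label{size}
\begin{split}
a^{-Xw_1}c^{-Zw_2}\,\xi_0^i\zeta_0^j(1-\zeta_0)^k
&=a^{X(j+\nu i-w_1)}\,c^{Z(-j-k-\mu i-w_2)}\,b^{Yk}\\
&\le e^{-H_2(w_1+w_2+w_3)},
\end{split}
\end{equation}
and this number is an integer.
On the other hand, $v$ measures divisibility by $b$, because $\xi_0\equiv1\pmod{b^y}$ and $\zeta_0\equiv1\pmod{b^Y}$.

\begin{lem}\label{lem-aux}
There is a nonzero $R\in\Z[\xi^{\pm1},\zeta^{\pm1}]$ with $v(R)\ge r\,\delta^*(R)$ and $v(R)\ge H_2.$
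If $\mu\gg1,$ then its exponents and coefficients can be taken $\ll1.$
\end{lem}

\begin{proof}
Let $\Delta$ be a large constant multiple of $H_2$, and put $\Lambda_1=B_1/r^4\ge\Lambda$.
Choose the sign so that $\pm\omega\ge0$.
Consider those $R$ with $v_1(R)\ge0$, $v_2(R)\ge-\Delta/H_2$, $v_3(R)\ge0$ which involve only the indices $i$ with
\[
-\frac{(1-q)\Delta}{q\Lambda_1}\le\pm i\le\frac{\Delta}{\Lambda_1}.
\]
The number of free coefficients of $f_i$ is at least $(\Delta-\Lambda_1|i|)/H_2-2$ when $\pm i\ge0$, and at least $(\Delta-\frac q{1-q}\Lambda_1|i|)/H_2-2$ otherwise.
Summing over $i$, we find that these $R$ form a space of dimension at least
\[
\frac{r^4\Delta^2}{2B_1B_2}\,\bigl(1-O(H_2/\Delta)\bigr).
\]
The requirement $v(R)\ge r^{3/2}\Delta$ consists of at most
\[
\frac{r^3\Delta^2}{2B_1B_2}\,\bigl(1+O(H_2/\Delta)\bigr)
\]
linear equations, so it has a nonzero solution.
This solution has $\delta(R)\le\Delta$ and $\wid R\le\Delta/(q\Lambda_1)\ll\Delta/(qH_1)$.
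Hence $\delta^*(R)\le r^{1/2}\Delta$ if $\sigma$ is small.
If $\mu\gg1$, then $q\gg1$, the exponents are bounded, and there are boundedly many equations with bounded integer coefficients.
\end{proof}

Fix a sufficiently small $\mu_0=\mu_0(N)>0$.
In the rest of this section we treat the main case
\[
\mu\le\mu_0.
\]
Here $\omega\ne0$.
Indeed, otherwise $\xi_0=t^i$ and $\zeta_0=t^j$ with $t\in\Q$ and $j>6i>0$.
The numerators $b^y$ and $b^Y$ of $1-t^i$ and $1-t^j$ have the same prime factors, contrary to Zsigmondy's theorem on primitive divisors.

\begin{lem}\label{lem-nonvan}
There is $R_0\in\Q[\xi^{\pm1},\zeta^{\pm1}]$ with $R_0(\psi)\ne0,$ $v(R_0)>0$ and
$v(R_0)\ge(1+\frac1{16N})\,\delta^*(R_0).$
\end{lem}

\begin{proof}
By Lemma \ref{lem-aux} and additivity, there is an irreducible $\phi=\sum f_i(\zeta)\xi^i$ with $v(\phi)>0$ and $v(\phi)\ge r\delta^*(\phi)$.
It is not an associate of $1-\zeta$, for which $v=\delta=B_2$.
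So $\phi(\xi,1)$ is nonzero, and it vanishes at $\xi=1$ to order at least $v(\phi)/B_1$.
Its extreme exponents $i<i'$ therefore satisfy $i'-i\ge v(\phi)/B_1$.

Choose exponents $j$ and $j'$ occurring in $f_i$ and $f_{i'}$.
As $f_i(1)\ne0$, we have $\omega i\ge v_3(\phi)$.
Thus the nonnegative numbers $j+\nu i-v_1(\phi)$ and $-j-\mu i-v_2(\phi)$ have sum at most $\delta(\phi)/H_2$.
The same is true for $(i',j')$.
We draw two conclusions.

First, multiply $\xi_0^i\zeta_0^j$ and $\xi_0^{i'}\zeta_0^{j'}$ by $a^{-Xv_1(\phi)}c^{-Zv_2(\phi)}$.
By \eqref{size} we get two positive integers not exceeding $e^{\delta(\phi)}$.
They are distinct because $\omega\ne0$, and they are congruent modulo $b^{\min\{y,Y\}}$.
Hence
\begin{equation}\label{delta1}
\delta(\phi)\ge\min\{B_1,B_2\}\ge B_1/N.
\end{equation}

Second, both $|j'-j+\nu(i'-i)|$ and $|j'-j+\mu(i'-i)|$ are at most $\delta(\phi)/H_2$.
If $j=j'$, then $v(\phi)\le H_1(i'-i)\le\delta(\phi)$, which is impossible.
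So $j\ne j'$, and eliminating $i'-i$ gives
\begin{equation}\label{delta2}
\Lambda\le(\mu+\nu)\,\delta(\phi)\le3\mu_0\,\delta(\phi).
\end{equation}

If $r=N+2$, then \eqref{delta1} gives $v(\phi)-B_1\ge2\delta^*(\phi)$.
Otherwise $B_1\le(N+2)^4\Lambda$, and \eqref{delta2} gives $B_1\le\delta(\phi)/(16N)$.
In either case,
\[
v(\phi)-B_1\ge\bigl(1+\tfrac1{16N}\bigr)\,\delta^*(\phi)>0.
\]

Now let $\phi_2=\xi\,\partial\phi/\partial\xi=\sum if_i(\zeta)\xi^i$.
It is coprime to $\phi$: its support lies in that of $\phi$, and it is not a constant multiple of $\phi$.
We have $v(\phi_2)\ge v(\phi)-B_1$.
None of the valuations $v_1,v_2,v_3,\ord_{\xi=0},-\deg_\xi$ is smaller on $\phi_2$ than on $\phi$.
Lemma \ref{lem-zariski}, applied to $\phi$ and $\phi_2$, gives $R_0$.
\end{proof}

\begin{lem}\label{lem-upper}
$qH_1\ll\log(2/q).$
\end{lem}

\begin{proof}
Replacing $R_0$ by a power, we may take $T=v(R_0)$ as large as we wish.
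Multiplying by a monomial, we arrange that $\ord_{\xi=0}R_0=0$ and $0\le v_1(R_0)<1$.
For small $\sigma$ we have $\delta(R_0)\le(1-7\sigma)T$.
Consider the family
\begin{equation}\label{family}
\xi^n\zeta^lR_0\qquad(0\le n\le\sigma T/H_1,\ \ 0\le l\le\sigma T/H_2).
\end{equation}
Let $w_s$ be the minimum of $v_s$ on it, and $D$ its largest degree in $\xi$.
Since $|\omega|\le\mu$,
\[
-H_2(w_1+w_2+w_3)\le(1-4\sigma)T,\qquad D\ll T/(qH_1).
\]
The family lies in the span of those $R=\xi^i\zeta^j(1-\zeta)^k$ with $0\le i\le D$, $k\ge0$ and $v_s(R)\ge w_s$ for all $s$.
We take these $R$ as the columns of a matrix.
For each of them, the three nonnegative numbers $v_s(R)-w_s$ have sum at most $T/H_2-qk$.
Hence $k\le T/B_2$ and $0\le j+\nu i\le1+T/H_2$.
As $\nu D\ll T/B_2$, it follows from \eqref{basic} that $k,|j|\ll T/H_1$.

We use two kinds of rows.
Those of the first kind are a basis chosen among the linear forms
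\[
R\mapsto[s^nt^l]\,R(1+s,1+t)\qquad(nB_1+lB_2<T).
\]
Those of the second kind are the forms
\[
R\mapsto a^{-Xw_1}c^{-Zw_2}\,[s^nt^l]\,R\bigl(\xi_0(1+s),\zeta_0(1+t)\bigr)
\]
with $n,l$ as in \eqref{family}.
Let $S_0$ and $S_1$ be the numbers of rows of each kind.
Then $S_0/S_1\ll H_1H_2/(B_1B_2)\ll1/q$.
All entries are integers.
The rows of the first kind vanish on the family \eqref{family}.
Those of the second kind are independent on it, as $R_0(\psi)\ne0$.
So there is a nonzero minor $\mathcal D$ of order $S_0+S_1$.

Expand a row of the second kind by Taylor's formula at $(1,1)$, in the $p$-adic sense for each $p\mid b$.
The terms of weight less than $T$ form a rational combination of rows of the first kind, which we may subtract.
The other terms are divisible by a power of $b$ whose logarithm is at least $T-nB_1-lB_2\ge(1-2\sigma)T$.
Therefore
\[
\log|\mathcal D|\ge(1-2\sigma)TS_1.
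\]
For an upper bound, apply Cauchy's inequality to the original entries.
Take $|s|=q$, with $|t|=1/2$ for the first kind and $|t|=1-\zeta_0\ge e^{-H_2}$ for the second.
The entries of the first kind are at most $(2/q)^{O(T/H_1)}$.
By \eqref{size}, those of the second kind are at most $e^{(1-3\sigma)T}(2/q)^{O(T/H_1)}$.
Comparing the two bounds for $\mathcal D$ gives
\[
\sigma TS_1\ll(S_0+S_1)\Bigl(\frac T{H_1}\log\frac2q+\log(S_0+S_1)\Bigr).
\]
Divide by $TS_1$ and let $T\to\infty$.
\end{proof}

We now apply Theorem \ref{th-gap}, with $\varepsilon=1$, to $c^Z-a^X=b^Y$.
The exponents $Z\ge1/\mu$ and $X\ge1/(2\mu)$ are large enough if $\mu_0$ is small.
By \eqref{basic} and Lemma \ref{lem-upper},
\[
h=\frac{H_2}{XZ}\le2\mu H_1\le2NqH_1\ll\log(2/q).
\]
Theorem \ref{th-gap} gives $q\gg(1+h)^{-3}\gg(\log(2/q))^{-3}$.
Hence $q\gg1$, and Lemma \ref{lem-upper} gives $H_1\ll1$.
This settles the main case.

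%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{th-main} for remaining case}\label{sec-4}
%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $\mu>\mu_0$, and suppose that $H_1$ is large.
By \eqref{hyp}, each of $X/x$, $Y/y$, $Z/z$ is $\asymp1$.
Take $R$ from Lemma \ref{lem-aux}.
The integer $a^{-Xv_1(R)}c^{-Zv_2(R)}R(\psi)$ is divisible by $e^{v(R)}$, which is a power of $b$.
By \eqref{size} it is $\ll e^{\delta(R)}$.
Since $v(R)-\delta(R)\gg H_2$, it is zero.

Thus $\psi$ lies on one of finitely many effectively computable curves, irreducible over $\Q$.
As the height of $\psi$ is large, it is a smooth point, the curve is absolutely irreducible, and $\xi,\zeta$ are nonconstant on it.
Let $\mathcal Z$ be the smooth projective model.
We no longer use the assumption $b^Y<a^X$.
So we may interchange $a$ and $b$, which replaces $(\xi,\zeta)$ by $(1-\xi,1-\zeta)$.

\begin{lem}\label{lem-div}
There are positive rationals $\rho_a,\rho_b,\rho_c$ and nonzero effective divisors $D_a,D_b,D_c$ with disjoint supports such that
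\begin{equation}\label{divs}
\begin{aligned}
\dv\xi&=D_a-D_c,&\quad\dv(1-\xi)&=D_b-D_c,\\
\dv\zeta&=\rho_aD_a-\rho_cD_c,&\quad\dv(1-\zeta)&=\rho_bD_b-\rho_cD_c
\end{aligned}
\end{equation}
outside at most one closed point $P_\infty.$
If $P_\infty$ occurs, then it is outside the three supports, and $\psi$ is close to one of its complex points$:$ the distance tends to $0$ effectively as $H_1\to\infty.$
\end{lem}

\begin{proof}
Let $\Sigma$ be the set of closed points where $\xi$ or $\zeta$ is $0$, $1$ or $\infty$.
Fix a large constant $C$.
Call $P\in\Sigma$ \emph{attained} if $|f_P(\psi)|_p>C$ for some prime $p$.
If $P$ is not attained, then the rational number $f_P(\psi)$ has bounded denominator and large height.
So it is large, and $\psi$ is close to a complex point of $P$.
This can happen for at most one $P$, which we call $P_\infty$.

For every prime $p$ we have $\log^+|\zeta_0^{-1}|_p=(X/x)\log^+|\xi_0^{-1}|_p$.
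By Lemma \ref{lem-weil}\,(i), every attained $P$ satisfies
\[
\max\{\ord_P\zeta,0\}=(X/x)\max\{\ord_P\xi,0\}+O(1/\log C).
\]
These orders are bounded integers, and $X/x\asymp1$.
So for large $C$ the functions $\xi$ and $\zeta$ have the same attained zeros, with a constant ratio $\rho_a$ of multiplicities.
The same argument applies to the zeros of $1-\xi$ and $1-\zeta$, and to the poles.
Finally, $1/\xi_0$, $1/(1-\xi_0)$ and $\xi_0$ have the large denominators $a^x$, $b^y$ and $c^z$.
By Lemma \ref{lem-weil}\,(ii), none of $D_a,D_b,D_c$ is zero.
\end{proof}

Suppose first that $\rho_c$ equals $\rho_a$ or $\rho_b$.
By symmetry let $\rho_a=\rho_c=j/i$ in lowest terms.
The divisor of $\zeta^i/\xi^j$ is supported on at most one closed point, so this function is constant.
Its value on $D_b$ is $1$.
Hence $\xi=t^i$ and $\zeta=t^j$, where $t$ is a monomial in $\xi,\zeta$ and a coordinate on $\mathcal Z$.
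We have $i\ne j$, since the two solutions are distinct.
At a primitive $\max\{i,j\}$-th root of unity, exactly one of $1-\xi$ and $1-\zeta$ vanishes.
So these roots make up $P_\infty$.
But $t(\psi)$ is positive and cannot be close to any of them, a contradiction.

Suppose next that $\rho_c$ differs from both $\rho_a$ and $\rho_b$.
Comparing degrees in \eqref{divs} shows that $P_\infty$ occurs.
It is not a pole of $\xi$ or $\zeta$, as $\psi\in(0,1)^2$.
Hence $\deg\zeta=\rho_c\deg\xi$, and counting zeros gives
\[
(\rho_a-\rho_c)\deg D_a=(\rho_c\ord_{P_\infty}\xi-\ord_{P_\infty}\zeta)\deg P_\infty.
\]
The same holds with $\rho_b,D_b,1-\xi,1-\zeta$.
So both $\xi\zeta$ and $(1-\xi)(1-\zeta)$ vanish at $P_\infty$.
By symmetry we may assume that $(\xi,\zeta)=(0,1)$ there.
Then $\rho_a>\rho_c>\rho_b$.
Choose positive integers $k,l$ such that $(\rho_a-\rho_c)k=(\rho_c-\rho_b)l$ and $\rho_ak,\rho_bl\in\Z$.
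By \eqref{divs} and the same argument as before, $F(\xi)=G(\zeta)$ holds on $\mathcal Z$, where
\[
F(\xi)=\xi^{\rho_ak}(1-\xi)^{\rho_bl},\qquad G(\zeta)=\lambda\,\zeta^k(1-\zeta)^l
\]
with a constant $\lambda$.
Evaluating at $\psi$ shows $\lambda>0$.
Each of $F,G$ has exactly one nonzero critical value, namely its maximum on $[0,1]$.
Call these values $F_0$ and $G_0$.

We claim that $(\xi,\zeta)=(1,0)$ at some point of $\mathcal Z$.
This contradicts \eqref{divs}, since such a point differs from $P_\infty$.

Let $F_0<G_0$.
The set $\{|G|<G_0\}$ consists of two disjoint topological discs, one containing $0$ and the other $1$.
Lift the segment $0\le\xi\le1$ to a path on $\mathcal Z(\CC)$ starting in $D_a$.
Along it $|G(\zeta)|\le F_0$, so $\zeta$ stays in the first disc.
The path therefore ends at $(1,0)$.
If $G_0<F_0$, we argue in the same way, letting $\zeta$ run from $1$ to $0$ and starting in $D_b$.

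Let $F_0=G_0$.
On $[0,1]$ write $F_0-F=f^2$ and $G_0-G=g^2$, with $f,g$ real analytic and increasing.
The point $\psi$ is near $(0,1)$.
So it lies on the analytic arc $f(\xi)=-g(\zeta)$ in the open unit square, and it is a smooth point of the curve $F=G$.
Hence the whole arc lies on our curve, and so does its end point $(1,0)$.

This proves the claim, and completes the deduction of Theorem \ref{th-main} from Theorem \ref{th-gap}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{th-gap}}\label{sec-5}
%%%%%%%%%%%%%%%%%%%%%%%%%%%

The notation of Sections \ref{sec-3} and \ref{sec-4} is now discarded.
Let $d=a^x-b^y>0$, so that $H=\log a^x$, and put $M=xy$.
Suppose that
\begin{equation}\label{contra}
\min\{x,y\}\ge1/\kappa,\qquad\log(2d)<\kappa H(1+h)^{-2-\varepsilon}.
\end{equation}
We choose constants in the following order: $m=\lceil140/\varepsilon\rceil$, a small $\eta>0$, the number $C_0$ of Lemma \ref{lem-primes}, a large $Q_0$, and a small $\kappa$.
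Unless otherwise indicated, the letter $C$ and the implied constants depend only on $m$.

We have $\gcd(x,y)=1$, since otherwise $d\ge e^{H/2}$.
Put $t_0=b^y/a^x$ and $u_0=1-t_0=de^{-H}$.
By \eqref{contra}, $u_0\le1/8$.

\subsection{Choice of parameters}
Put
\begin{gather*}
Q=\bigl\lceil Q_0(1+h)^{1+\varepsilon/2}\bigr\rceil,\qquad k_0=\lceil3(\log Q)/h\rceil,\\
K=2mQk_0,\qquad\omega=K/M,\qquad\rho=\sqrt{Kh}=\sqrt{\omega H}.
\end{gather*}
Then $6mQ\log Q\le\rho^2\le2mQ(h+3\log Q)$ and $h\le Q^{1-\varepsilon/3}$.
Hence
\begin{equation}\label{rho}
1\le\rho\le Q^{1-\varepsilon/7}.
\end{equation}
Also $\rho^2\ll_{Q_0}(1+h)^{2+\varepsilon}$, so $\omega\log(2d)\ll_{Q_0}\kappa$ by \eqref{contra}.
Thus $\omega$ is as small as we wish, and $d^{\,\omega}\le2$.

For each integer $k$ with $K<k\le2K$, write $k=\beta x-\alpha y$ with $0\le\alpha<x$, and put
\[
\mu(k)=\alpha/x,\qquad\nu(k)=\beta/y,\qquad\theta(k)=b^\beta/a^\alpha.
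\]
Note that $\nu(k)-\mu(k)=k/M$.
Call $k$ \emph{admissible} if $\|j\mu(k)\|\ge4C_0\omega$ for $1\le j\le2C_0$.
If $k$ is not admissible, then $jk\equiv iy\pmod x$ for some such $j$ and some $|i|<4C_0K/y$.
The number of these $k$ is
\[
\ll_{C_0}(K/x+1)(K/y+1)=K(\omega+1/x+1/y+1/K).
\]
So at least $K/2=mQk_0$ values of $k$ are admissible.

By Dirichlet's theorem, each $k$ has an integer $q$ with $1\le q\le Q$ and $\|q\theta(k)\|\le1/Q$.
Some $q$ serves for $mk_0$ admissible values.
Among them choose $k_1,\dots,k_m$ with mutual differences at least $k_0$.
Write $\mu_r,\nu_r,\theta_r$ for the corresponding numbers, and $\omega_r=\nu_r-\mu_r\in(\omega,2\omega]$.
There are integers $n_r$ with
\begin{equation}\label{approx}
|q\theta_r-n_r|\le1/Q,\qquad\theta_r=t_0^{\nu_r}e^{\omega_rH}\ge\tfrac12e^{\omega_rH}.
\end{equation}
This is the gain from the box principle: one denominator $q\le Q$ gives accuracy $1/Q$ for $m$ numbers at once.

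Choose $\tau\in\Q$ with $\log(\rho qQ)-1\le\tau H\le\log(\rho qQ)$.
Then $1\le\tau H\le3\log Q$, so $\tau\le k_0/M$.
Together with admissibility, this gives
\begin{equation}\label{sep}
\tau\le\omega_r\le\min\{\mu_r,1-\nu_r\},\qquad\|\omega_r-\omega_{r'}\|\ge\tau\quad(r\ne r').
\end{equation}

Let $\mathcal P$ be the set of primes $p$ with $C_0/\omega<p\le\eta/\tau$.
For $p\in\mathcal P$, let $I_p$ be the set of $r$ with $\{p\mu_r\}-\{p\nu_r\}\ge\eta$.
For other primes let $I_p$ be empty.
Writing $i\mu_r+j\nu_r=(i+j)\mu_r+j\omega_r$, we see that $\|i\mu_r+j\nu_r\|\ge\omega$ whenever $0<\max\{|i|,|j|\}\le C_0$.
So Lemma \ref{lem-primes} applies for all $P\ge C_0/\omega$.
Since $\omega/\tau=\rho^2/(\tau H)$ and $Q_0$ is large, partial summation gives
\begin{equation}\label{primesums}
\begin{split}
\sum_{p\in\mathcal P}\frac{\log p}p&=2\log\rho+O(\eta\log Q),\\
\sum_{p\,:\,r\in I_p}\frac{\log p}p&=\log\rho+O(\eta\log Q)\qquad(1\le r\le m).
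\end{split}
\end{equation}

\subsection{A space of polynomials}
All numbers above are now fixed.
Let $D\to\infty$ through integers for which
\[
L=2\omega D,\qquad J=\frac{\tau D}{m+1}
\]
are integers.
We use variables $t,V_1,\dots,V_m$, and put $u=1-t$ and $T_r=V_r-1$.
For a multi-index $\bi$, write $\bm\mu\bi=\sum_r\mu_ri_r$, and similarly $\bm\nu\bi$ and $\bm\omega\bi$.
Let $\Gamma$ be the $\Q$-space of polynomials
\[
R=\sum_{|\bi|\le D}f_\bi(t)V^\bi=\sum_{|\bl|\le D}g_\bl(t)T^\bl
\]
satisfying the following two conditions:
\begin{gather}
\text{the exponents of $f_\bi$ lie in }[\,\bm\nu\bi,\ \bm\mu\bi+L+2J\,],\label{supp}\\
\ord_{t=1}g_\bl\ge L-\bm\omega\bl.\label{van}
\end{gather}
If $|\bi|$ is the degree of $R$ in $V$, then $f_\bi=g_\bi$.
In that case $f_\bi$ is a combination of the polynomials
\[
e_{\bi,j}=t^{\lceil\bm\nu\bi\rceil+j}\,u^{L-\lfloor\bm\omega\bi\rfloor}\qquad(0\le j\le d_\bi),
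\]
where $d_\bi=2J+\lfloor\bm\mu\bi\rfloor+\lfloor\bm\omega\bi\rfloor-\lceil\bm\nu\bi\rceil$ lies in $[2J-2,2J]$.
A \emph{standard basis} is a family in $\Gamma\otimes\CC$ of the form
\[
R_{\bi,j}=e_{\bi,j}V^\bi+(\text{terms of lower degree in }V)\qquad(|\bi|\le D,\ 0\le j\le d_\bi).
\]
Such a family is a basis, and any two of them differ by a unipotent matrix.
We shall construct one for each prime and one for the Archimedean place.
In particular, $S=\dim\Gamma$ is at most $(2J+1)\binom{D+m}m$.

We define two families of linear forms on $\Gamma$.
The first is
\[
A_{j,\bl}(R)=[u^j]\,g_\bl\qquad(|\bl|\le D,\ \ L-\bm\omega\bl\le j\le D).
\]
Call $A_{j,\bl}$ \emph{low} if $j<L-\bm\omega\bl+\tau(D-|\bl|)$.
We order this family by putting the low forms first, and arranging each of the two groups by increasing $j$.
The second family is
\[
B_{j,\bl}(R)=q^Da^{x(L+2J)}\,[s^jY^\bl]\,
R\Bigl(t_0(1+s),\frac{n_1+Y_1}{q\theta_1},\dots,\frac{n_m+Y_m}{q\theta_m}\Bigr),
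\]
with $0\le j<J-2$ and $|\bl|\le D/m$.
Its cardinality $S_1$ satisfies $S_1\gg S$.
We have $t_0^j\theta^{-\bi}=b^{y(j-\bm\nu\bi)}a^{x(\bm\mu\bi-j)}$.
So, by \eqref{supp}, $B_{j,\bl}(R)$ is an integer whenever $R$ has integer coefficients.

\subsection{Zero estimate}

\begin{lem}\label{lem-zero}
The low forms and the forms $B_{j,\bl}$ are together linearly independent.
The forms $A_{j,\bl}$ span the dual of $\Gamma.$
\end{lem}

\begin{proof}
Let $\mathcal V$ be the $\CC(t)$-space with basis $1,V_1,\dots,V_m$.
At each $P\in\PP^1(\CC)$ we choose a basis of $\mathcal V$ with weights:
\begin{center}
\begin{tabular}{c|c|c}
$P$&basis&weights\\\hline
$0$&$1,\ V_r$&$0,\ -\nu_r$\\
$\infty$&$1,\ V_r$&$0,\ \mu_r$\\
$1$&$1,\ T_r$&$-\tau,\ \omega_r$\\
other&$1,\ V_r$&$0,\ 0$
\end{tabular}
\end{center}
The weighted order of a vector at $P$ is the minimum, over its coordinates, of the order of the coordinate plus the weight.
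This extends to exterior and symmetric powers by adding weights.
The degree of a subspace $U$ is the sum over $P$ of the weighted orders of a generator of $\det U$.
Thus $\deg\mathcal V=-\tau$.
We claim that
\begin{equation}\label{stable}
\deg U\le-\tau\quad\text{for every subspace }U\ne0.
\end{equation}

If $1\in U$, then $U$ has a basis consisting of $1$ and vectors $V_r-\sum_{r'\notin I}\chi_{rr'}V_{r'}$ for $r$ in some set $I$.
The coordinate of its determinant indexed by $1$ and $I$ equals $1$ at every $P$, and its weights add up to $-\tau$.
This gives \eqref{stable}.

If $1\notin U$, then $U$ has a basis $V_r-\chi_r-\sum_{r'\notin I}\chi_{rr'}V_{r'}$ with $r\in I$.
The coordinate indexed by $I$ equals $1$ at every $P$, and its weights add up to $0$.
So $\deg U\le\sum_P\min\{0,o_P\}$, where $o_P$ is the weighted order of any other coordinate minus that of this one.
If some $\chi_{rr'}$ is nonzero, use the coordinate $\pm\chi_{rr'}$.
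Then $\sum_Po_P=0$, and $|o_1|\ge\tau$ by \eqref{sep}, so \eqref{stable} follows.
Otherwise use the coordinate in which $V_r$ is replaced by $1$.
Then
\[
o_0=\ord_0\chi_r+\nu_r,\quad o_\infty=\ord_\infty\chi_r-\mu_r,\quad o_1=\ord_1(\chi_r-1)-\tau-\omega_r,
\]
and $o_P=\ord_P\chi_r$ elsewhere.
If all $o_P$ exceeded $-\tau$, then by \eqref{sep} the function $\chi_r$ would have no pole, would vanish at $\infty$, and would equal $1$ at $1$.
This is absurd, so \eqref{stable} holds.

Let $\pi\colon\mathcal Y\to\PP^1$ be a Galois cover whose ramification indices over $0,1,\infty$ clear the denominators of all weights, for instance a Fermat curve.
The vectors of nonnegative weighted order define a vector bundle $\mathcal W$ on $\mathcal Y$, of slope $-\tau\deg\pi/(m+1)$.
A maximal destabilizing subbundle would be Galois invariant, and so would come from a subspace of $\mathcal V$.
Hence $\mathcal W$ is semistable by \eqref{stable}.
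By Proposition \ref{prop-sym}, so is
\[
\mathcal S=\operatorname{Sym}^D\mathcal W\otimes\pi^*\mathcal O\bigl((L+2J)[\infty]-L[1]\bigr),
\]
whose slope is $J\deg\pi$.

Conditions \eqref{supp} and \eqref{van} are local at $0,\infty$ and $1$.
They define a vector bundle $\mathcal E$ on $\PP^1$ with $H^0(\mathcal E)=\Gamma\otimes\CC$.
Let $\mathcal E'\subset\mathcal E$ be the subsheaf on which the low forms vanish.
By the choice of weights,
\[
\mathcal S\bigl(-\pi^*([0]+[1]+[\infty])\bigr)\subset\pi^*\mathcal E'\subset\mathcal S.
\]
Write $\mathcal E'$ as a direct sum of line bundles.
Each is both a subsheaf and a quotient of $\mathcal E'$, so by semistability its degree lies in $[J-3,J]$.
Hence $H^1(\mathcal E'(-(J-2)[t_0]))=0$, which gives the first assertion.
Also $H^0(\mathcal E'(-(J+1)[1]))=0$.
This gives the second assertion, because $L+\tau D+J+1\le D$.
\end{proof}

\subsection{Standard bases at the primes}
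For a prime $p$, put $E_p(\bi)=\sum_{r\in I_p}\lfloor i_r/p\rfloor$.

\begin{lem}\label{lem-padic}
For every prime $p$ there are a standard basis with integer coefficients and linear forms $\tilde A_{j,\bl}$ such that
\[
\ord_p\tilde A_{j,\bl}(R_{\bi,j'})\ge E_p(\bi)-E_p(\bl),
\]
and $\tilde A_{j,\bl}-A_{j,\bl}$ is a combination of forms which precede $A_{j,\bl}.$
\end{lem}

\begin{proof}
We use twice the fact that any $e$ consecutive powers of $t$ form a $\Z$-basis of $\Z[t^{\pm1}]/(u^e)$.
For $r\in I_p$, the number of integers in $(p\mu_r,p\nu_r]$ is
\[
p\omega_r+\{p\mu_r\}-\{p\nu_r\}\ge p(\omega_r+\tau).
\]
So there is $w_r\in\Z[t^{\pm1}]$, with exponents in $[-p\nu_r,-p\mu_r]$, such that
\begin{equation}\label{w}
\ord_{t=1}(w_r-1)\ge p(\omega_r+\tau).
\end{equation}
For $r\in I_p$, replace $V_r^{i_r}$ in $V^\bi$, and $T_r^{i_r}$ in $T^\bi$, by
\[
V_r^{\,i_r\bmod p}\,(V_r^p-w_r)^{\lfloor i_r/p\rfloor}\quad\text{and}\quad
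T_r^{\,i_r\bmod p}\,(T_r^p+1-w_r)^{\lfloor i_r/p\rfloor},
\]
respectively.
Call the results $\tilde V_\bi$ and $\tilde T_\bi$.
If $fV^\bi$ satisfies \eqref{supp}, then so does $f\tilde V_\bi$.

Write $R=\sum\tilde g_\bl\tilde T_\bl$, and put $\tilde A_{j,\bl}(R)=[u^j]\tilde g_\bl$.
The difference $\tilde g_\bl-g_\bl$ is a combination of the products $g_{\bl+p\bn}\prod_r(w_r-1)^{\bn(r)}$, where $\bn$ runs over nonzero multi-indices supported on $I_p$.
The same holds with $g$ and $\tilde g$ exchanged.
By \eqref{w}, condition \eqref{van} for all $g_\bl$ is equivalent to the same condition for all $\tilde g_\bl$.
Moreover, $\tilde A_{j,\bl}-A_{j,\bl}$ involves only forms with smaller first index, and only low ones if $A_{j,\bl}$ is low.

Since $V_r^p-w_r\equiv T_r^p+1-w_r\pmod p$, expansion in powers of the monic polynomials $T_r^p+1-w_r$ gives
\begin{equation}\label{triang}
\tilde V_\bi=\tilde T_\bi+\sum_{\bl<\bi}c_{\bi\bl}\,\tilde T_\bl,\qquad c_{\bi\bl}\in p^{E_p(\bi)-E_p(\bl)}\,\Z[t^{\pm1}].
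\end{equation}
Here multi-indices are compared componentwise.
Start from $e_{\bi,j'}\tilde V_\bi$, and go through the indices $\bl<\bi$ by decreasing $|\bl|$.
At each step subtract $f\tilde V_\bl$, where $f$ has exponents in $[\bm\nu\bl,\bm\mu\bl+L+2J]$ and is congruent to the current $\tilde g_\bl$ modulo $u^{L-\lfloor\bm\omega\bl\rfloor}$.
The interval is long enough for this.
By \eqref{triang} and induction, $\tilde g_\bl$ is always divisible by $p^{E_p(\bi)-E_p(\bl)}$, and $f$ can be taken divisible by the same power.
The result is the required $R_{\bi,j'}$.
\end{proof}

\subsection{A standard basis at the Archimedean place}
We need the following analytic function.
Its growth of order two in $\lambda$ is what produces the square root in the definition of $\rho$.

\begin{lem}\label{lem-G}
Let $\mu<\nu$ be multiples of $1/M$ such that $\gamma=\nu-\mu$ satisfies $\gamma\le\min\{\mu,1-\nu\}.$
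Let $f=1$ or $f=t^3.$
There is a holomorphic function $G(t,\lambda)$ on $\CC^*\times\CC$ with $G(t,0)=f$ and the following properties.
\begin{itemize}
\item[\rm(i)] $[\lambda^n]\,G$ is a Laurent polynomial with exponents in $[-\nu n,\,3-\mu n].$
\item[\rm(ii)] $[\lambda^n]\,(e^\lambda G)$ vanishes at $t=1$ to order at least $\gamma n.$
\item[\rm(iii)] $|e^\lambda G|\le M\exp\bigl(C(1/\gamma+\gamma|\lambda|^2)\bigr)$ for $|u|=1/2,$ with $C$ absolute.
\end{itemize}
\end{lem}

\begin{proof}
Let $\Omega=(\CC\setminus\{0,1\})\times\CC$.
Put $\varphi(t)=t^{-\nu}u^{\gamma-1}$ and $\Lambda=\lambda u\varphi$.
These functions are multivalued, but their absolute values are well defined.
If $s$ is a local primitive of $\varphi$, then $(s,\Lambda)$ are local coordinates on $\Omega$.

Let $\mathfrak m$ be the probability measure $(\varkappa/\pi)|\varphi|^2dA$ on $\CC$, where $dA$ is area and $\varkappa$ is a constant.
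The hypothesis on $\gamma$ gives $\varkappa\asymp\gamma$.
It also shows that the spherical density of $\mathfrak m$ at $w$ is $\ll\gamma\sum_{e\in\{0,1,\infty\}}[w,e]^{2\gamma-2}$, where $[\,\cdot\,,\cdot\,]$ is the chordal distance.
Define
\[
\chi(t)=\int\frac{1-w}{t-w}\,d\mathfrak m(w),\qquad\Psi(t)=\int\log|t-w|^2\,d\mathfrak m(w).
\]
The density bound gives $\int|\log[t,w]|\,d\mathfrak m(w)\ll1/\gamma$ for all $t\in\PP^1$, and so
\begin{equation}\label{Psi}
\Psi(t)=\log(1+|t|^2)+O(1/\gamma).
\end{equation}
We have $\chi\ll1$ for $1/4\le|u|\le3/4$, and $\chi-1=u\int d\mathfrak m(w)/(t-w)$.
Estimating the integrals directly, we also get
\begin{equation}\label{chi}
\chi=O(|t|^{-\nu})\ \text{at }0,\quad\chi=O(|t|^{-\mu})\ \text{at }\infty,\quad\chi-1=O(|u|^\gamma)\ \text{at }1.
\end{equation}
In \eqref{chi} the constants may depend on $\mu$ and $\nu$.

Since $\partial\chi/\partial\bar t=\varkappa u|\varphi|^2$, the function $\lambda\chi-\varkappa\Lambda\bar s$ is holomorphic.
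Similarly $\Psi-\varkappa|s|^2$ is harmonic.
Therefore
\[
\Phi_0=-2\operatorname{Re}(\lambda\chi)+2\varkappa|\Lambda|^2+2\Psi
\]
has Levi form at least $\varkappa(|d\Lambda|^2+|ds|^2)$.
With $\delta=1/M$, put
\[
\Phi=\Phi_0+\log|\Lambda|^2+(1-\delta)\log|tu|^2+3\delta\log(1+|t|^2).
\]
We integrate against $dA(t)\,dA(\Lambda)$.
This differs from Lebesgue measure in $(t,\lambda)$ by a pluriharmonic weight, so Proposition \ref{prop-L2} applies to it.

Fix a smooth function $\Theta$ on $[0,\infty)$ which equals $1$ near $0$ and vanishes on $[1,\infty)$.
Put $G_0=f\,\Theta(|\Lambda|^2)\,e^{-\lambda\chi}$.
Then
\[
\alpha=\bar\partial G_0=fe^{-\lambda\chi}\Lambda\,\bigl(\Theta'\,d\bar\Lambda-\varkappa\Theta\,d\bar s\bigr).
\]
By \eqref{Psi},
\[
\int_\Omega|\alpha|^2e^{-\Phi}\le e^{C/\gamma}\int_\CC\frac{|f|^2\,|tu|^{2\delta-2}}{(1+|t|^2)^{2+3\delta}}\,dA\ll Me^{C/\gamma}.
\]
Let $g$ be given by Proposition \ref{prop-L2}, and put $G=G_0-g$.
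Then $G$ is holomorphic on $\Omega$, and $g$ is smooth.
Since $|\Lambda|^{-2}$ is not integrable near $\Lambda=0$, we have $g(t,0)=0$, that is, $G(t,0)=f$.
Further,
\begin{equation}\label{L2}
\int_{|\Lambda|\ge1}|G|^2e^{-\Phi}\ll Me^{C/\gamma}.
\end{equation}

On $1\le|\Lambda|\le2$, by \eqref{chi}, the function $\lambda\chi$ is bounded near $t=0$ and $t=\infty$, and $\lambda(\chi-1)$ is bounded near $t=1$.
By \eqref{L2} and Parseval's identity, the functions
\[
\bigl|[\lambda^n]G\bigr|^2|t|^{2\nu n+2\delta-2},\quad
\bigl|[\lambda^n]G\bigr|^2|t|^{2\mu n-8-2\delta},\quad
\bigl|[\lambda^n](e^\lambda G)\bigr|^2|u|^{-2\gamma n+2\delta-2}
\]
are integrable near $0$, $\infty$ and $1$, respectively.
So $[\lambda^n]G$ has order greater than $-\nu n-\delta$ at $0$ and degree less than $3-\mu n+\delta$.
Also $[\lambda^n](e^\lambda G)$ has order greater than $\gamma n-\delta$ at $1$.
As $\mu,\nu,\gamma$ are multiples of $\delta$, this proves (i) and (ii).
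By the maximum principle, $G$ extends across $t=1$.

For $|u|=1/2$ and $|\lambda|\ge10$, apply the mean value inequality on the polydisc of radii $(1/4,1)$ about $(t,\lambda)$.
There $|\Lambda|\ge1$ and $\Phi\le C(1/\gamma+\gamma|\lambda|^2)$, because $|\lambda|\le1/\gamma+\gamma|\lambda|^2$.
So \eqref{L2} gives (iii).
The case $|\lambda|<10$ follows by the maximum principle.
\end{proof}

\begin{lem}\label{lem-arch}
There is a standard basis in which the coefficients $g_\bl$ of $R_{\bi,j}$ satisfy
$|g_\bl|\le C^D\rho^{|\bi|-|\bl|}$ on $|u|=1/2.$
\end{lem}

\begin{proof}
Let $n=\lfloor(J-1)/(3m)\rfloor$, so that $n\asymp\tau D$ and $6mn\le d_\bi$.
If $j\le3mn$, put $f=1$ and $e=e_{\bi,j}$.
Otherwise put $f=t^3$ and $e=e_{\bi,j-3mn}$.
Apply Lemma \ref{lem-G} to $\mu_r,\nu_r$ and $f$, and put $G_r(t,\lambda)=G(t,\lambda/n)^n$.
Then $G_r$ satisfies (i) with $3$ replaced by $3n$, and it satisfies (ii).
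Define
\[
R_{\bi,j}=e(t)\prod_rG_r\Bigl(t,\frac{\partial}{\partial V_r}\Bigr)V^\bi.
\]
This has leading term $e_{\bi,j}V^\bi$, and it satisfies \eqref{supp} by (i).
Since $V^\bi=\exp(\sum_r\partial/\partial T_r)\,T^\bi$, we have
\[
g_\bl=e(t)\prod_r\frac{i_r!}{l_r!}\,[\lambda^{i_r-l_r}]\,\bigl(\exp(\lambda)G_r\bigr)\qquad(\bl\le\bi),
\]
and $g_\bl=0$ for other $\bl$.
So \eqref{van} holds by (ii).

On $|u|=1/2$ and $|\lambda|=D/\rho$, property (iii) gives
\[
\log|\exp(\lambda)G_r|\le n\log M+C\Bigl(\frac n\omega+\frac{\omega D^2}{n\rho^2}\Bigr)
\ll D\Bigl(\tau\log M+\frac\tau\omega+\frac1{\tau H}\Bigr)\ll D.
\]
In the last step we used $\tau\le3(\log M)/H$ and $H\ge\sqrt M\log2$.
By Cauchy's inequality, the coefficient of $\lambda^k$ in $\exp(\lambda)G_r$ is at most $C^D(\rho/D)^k$.
As $i_r!/l_r!\le D^{i_r-l_r}$ and $|e(t)|\le C^D$, the lemma follows.
\end{proof}

\subsection{The determinant}
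List the forms $B_{j,\bl}$ first, and then the forms $A_{j,\bl}$ in their order.
Keep a form when it is independent of its predecessors.
By Lemma \ref{lem-zero} we keep exactly $S$ forms, including all the $B_{j,\bl}$ and all the low forms.
Let $\mathcal D\ne0$ be the determinant of their values on a standard basis.
It does not depend on the standard basis, and it is an integer by Lemma \ref{lem-padic}.
Put
\[
W_r=\sum_{\text{columns }(\bi,j)}i_r\ -\sum_{\text{kept }A_{j,\bl}}l_r,\qquad W=W_1+\dots+W_m.
\]
Then $|W_r|\le SD$.

We first bound $\mathcal D$ from below.
For a prime $p$, use the basis of Lemma \ref{lem-padic}.
Replacing each kept $A_{j,\bl}$ by $\tilde A_{j,\bl}$ does not change $\mathcal D$, because every earlier form is a combination of earlier kept forms.
An entry in a row $B_{j,\bl}$ is an integer, so its order at $p$ is at least $0\ge E_p(\bi)-D/p$.
Hence
\[
\ord_p\mathcal D\ge\sum_{r\in I_p}\frac{W_r}p-\frac{S_1D}p-mS.
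\]
Summing over $p\in\mathcal P$ and using \eqref{primesums}, we obtain for large $D$
\begin{equation}\label{lower}
\log|\mathcal D|\ge W\log\rho-2S_1D\log\rho-O(\eta SD\log Q).
\end{equation}

For the upper bound we use the basis of Lemma \ref{lem-arch}.
By Cauchy's inequality,
\begin{equation}\label{Abound}
|A_{j,\bl}(R_{\bi,j'})|\le C^D\rho^{|\bi|-|\bl|}.
\end{equation}
By subtracting multiples of the low rows, we may replace $B_{j,\bl}(R)$ by $B_{j,\bl}(R^*)$.
Here $R^*$ is obtained from $R$ by deleting the terms $u^jT^\bl$ which correspond to low forms.
On the polydisc $|s|\le u_0$, $|Y_r|\le1/Q$, we have by \eqref{approx}
\[
|2u|\le4de^{-H}\le\tfrac12,\qquad|T_r|\le\frac{4e^{-\omega_rH}}{qQ}.
\]
So the terms of $R_{\bi,j'}^*$ with a given $\bl$ contribute at most
\[
C^D\rho^{|\bi|-|\bl|}\,(4de^{-H})^{L-\bm\omega\bl+\tau(D-|\bl|)}\,\frac{e^{-H\bm\omega\bl}}{(qQ)^{|\bl|}}.
\]
We have $d^{L+\tau D}\le8^D$ and $e^{\tau H}\asymp\rho qQ$.
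Hence $|R_{\bi,j'}^*|\le C^D\rho^{|\bi|}e^{-LH}(\rho qQ)^{-D}$ on the polydisc.
Cauchy's inequality costs a factor at most $u_0^{-J}Q^{D/m}\le e^{JH}Q^{D/m}$.
The factor in the definition of $B_{j,\bl}$ is $q^De^{(L+2J)H}$.
As $3JH\le9D(\log Q)/m$, we get
\begin{equation}\label{Bbound}
|B_{j,\bl}(R_{\bi,j'}^*)|\le C^D\rho^{|\bi|}\bigl(\rho\,Q^{1-10/m}\bigr)^{-D}.
\end{equation}
Expanding the determinant with \eqref{Abound} and \eqref{Bbound} gives
\begin{equation}\label{upper}
\log|\mathcal D|\le W\log\rho-S_1D\bigl(\log\rho+(1-10/m)\log Q\bigr)+O(SD).
\end{equation}

The term $W\log\rho$ is the same in \eqref{lower} and \eqref{upper}, so it cancels.
Since $S\ll S_1$, what remains is
\[
(1-10/m)\log Q\le\log\rho+O(\eta\log Q+1).
\]
By \eqref{rho} and $10/m\le\varepsilon/14$, this gives $\varepsilon\log Q\ll\eta\log Q+1$.
The implied constant depends only on $m$.
This is false for small $\eta$ and large $Q_0$.
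Hence \eqref{contra} is impossible, and Theorem \ref{th-gap} is proved.

%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs of corollaries}\label{sec-6}
%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{proof}[Proof of Corollary $\ref{cor-terai}$]
If there is a second solution, label the two so that $z\le Z$.
Then still $c^z\le\min\{a,b\}^N$, so \eqref{hyp} holds.
\end{proof}

\begin{proof}[Proof of Corollary $\ref{cor-bennett}$]
Let $(x,y)$ and $(X,Y)$ be two such solutions, with $y<Y$.
By \cite[Theorem 1.4]{Ben}, at most one solution has $b^y\ge6000c$.
Hence $a^x<6001c$.
This settles the case $c=1$.
For $c>1$ it gives $a^x\le c^{14}\le\min\{c,b^y\}^{14N}$.
Apply Theorem \ref{th-main} to the equations $b^y+c=a^x$ and $b^Y+c=a^X$.
\end{proof}

\begin{proof}[Proof of Corollary $\ref{cor-pillai}$]
We may assume $\varepsilon\le1$.
When one exponent is fixed, the equation has finitely many solutions, and they are effectively computable \cite[Ch.\,12]{ShTi}.
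So we may assume $x,y\ge1/\kappa(\varepsilon)$.
If $h\le1$, then Theorem \ref{th-gap} gives $\kappa H\le8\log(2d)$.
Otherwise $1<h\le(xy)^{1-\varepsilon}$, and it gives
\[
\kappa xy\le8h^{1+\varepsilon}\log(2d)\le8(xy)^{1-\varepsilon^2}\log(2d).
\]
This bounds $xy$, and hence $a^x$.
\end{proof}

\begin{rem}\label{rem-LM}\rm
For a solution to \eqref{sys}, the number $\Delta=|xY-Xy|$ is nonzero \cite[Lemma 3.3]{HuLe}.
Reducing the system modulo $c^z$ shows that $a^\Delta$ and $b^\Delta$ are congruent to $\pm1$.
So \eqref{hyp} holds with $N=\Delta+1$.
By Theorem \ref{th-main}, all three bases are effectively bounded in terms of $\Delta$ alone.
Miyazaki and Pink \cite[Lemma 4.8]{MiyPi3} bound $x,y,X,Y$ effectively in terms of $c$.
This recovers Proposition \ref{prop-LM} without Ridout's theorem or the Subspace Theorem.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Concluding remarks}
%%%%%%%%%%%%%%%%%%%%%%%%%%%

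The exponent $2$ in Corollary \ref{cor-pillai} is the limit of the argument in Section \ref{sec-5}.
The box principle gains a factor of about $K$, and $K<xy$.
The loss left after the cancellation is $\rho=\sqrt{Kh}$.
So the argument needs $h<xy$.

To prove Conjecture \ref{atmost1} up to finitely many exceptions, it remains to treat the systems \eqref{sys} in which some summand is $(c^z)^{o(1)}$.
The following is the simplest instance.
By Corollary \ref{cor-bennett} with $c=a-b$, it is solved when $y/x$ is bounded.

\begin{prob}\rm
Show that the equation $a^x-a=b^y-b$ has only finitely many solutions in integers $a>b>1$ and $y>x>1$ with $\gcd(a,b)=1$.
\end{prob}

\end{document}
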